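\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\F}{\mathbb F}
\newcommand{\SSS}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\mathrm d}

\begin{document}
\title[Inviscid limits with degenerate viscosities]{On the inviscid limits of weak solutions to the 3D isentropic compressible Navier--Stokes equations with degenerate viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the inviscid limits of finite-energy weak solutions to the unforced three-dimensional isentropic compressible Navier--Stokes equations on the torus, when the viscosity coefficients are constant multiples of $\epsilon\rho^\delta$ with $\delta>1$, and $1<\gamma\le 5/3$. First, we prove that these limits are exactly the dissipative solutions of the Euler equations. In particular, every entropy weak solution is the strong limit, in the energy space, of global weak solutions that satisfy the energy equality and have the Bresch--Desjardins regularity. Their viscous dissipation converges to the energy lost by the entropy solution. Second, for a dense set of initial data, every dissipative solution is reached by viscous solutions whose data do not depend on $\epsilon$. The result on entropy solutions extends to $\gamma>5/3$ on finite time intervals if the density is continuous in time with values in $L^\gamma$. We assume no symmetry, no smallness and no Bresch--Desjardins relation. The proof is a convex integration scheme in which the Reynolds stress is carried by fast jets inside thin, almost empty channels.
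\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega=\R^3/\mathbb Z^3$. The density $\rho\ge0$ and the velocity $u$ of a viscous isentropic gas in $\Omega$ obey the compressible Navier--Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\[4pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=\dv\mathbb T.
\end{cases}
\end{equation}
The pressure and the viscous stress are
\begin{equation}\label{law}
P=A\rho^\gamma,\qquad \mathbb T=\epsilon\rho^\delta\,\SSS(\nabla u),\qquad
\SSS(M)=\alpha(M+M^\top)+\beta(\tr M)\I,
\end{equation}
so the viscosity coefficients are $\mu=\epsilon\alpha\rho^\delta$ and $\lambda=\epsilon\beta\rho^\delta$. Throughout the paper $0<\epsilon\le1$ and
\begin{equation}\label{par}
A>0,\qquad \gamma>1,\qquad \delta>1,\qquad \alpha>0,\qquad 2\alpha+3\beta\ge0 .
\end{equation}
Setting $\epsilon=0$ and $m=\rho u$ gives the isentropic Euler equations
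\begin{equation}\label{EU}
\rho_t+\dv m=0,\qquad m_t+\dv\F(\rho,m)=0,\qquad \F(\rho,m)=\frac{m\otimes m}{\rho}+P(\rho)\I .
\end{equation}

Viscosities of the form \eqref{law} come from the Chapman--Enskog expansion \cite{CC}, in which $\mu$ is a power of the temperature and hence, along an isentrope, of the density. A monatomic ionized gas corresponds to $\gamma=\delta=5/3$, a case covered by all our results.

For smooth flows the limit $\epsilon\to0$ is well understood in several settings. Building on \cite{Gr,XZ}, Geng, Li and Zhu \cite{GLZ} proved that the expanding regular solutions of \eqref{NS} with vacuum converge to those of \eqref{EU} on every time interval. See \cite{HXY} for expanding flows with spherical symmetry. For flows with shocks, most of the theory is one-dimensional. Chen and Perepelitsa \cite{CP} obtained entropy solutions as limits for large data, and uniqueness of the limit was established for weak shocks in \cite{KV} and for small $BV$ solutions in \cite{CKV}. In several dimensions, spectrally stable shock fronts are limits of suitably prepared viscous solutions \cite{GMWZ}. Recently Chen, Cheng, Vasseur and Wang \cite{CCVW} showed that a weak planar shock is selected by the two-dimensional system with $\mu=\epsilon\rho$, for data that are exponentially close to planar ones.

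General multi-dimensional entropy solutions are highly non-unique \cite{DS,CDK,CVY,BM}, and it has long been hoped that vanishing viscosity would single out the physical ones. The inviscid limit problem for such solutions is the open problem with which the introduction of \cite{GLZ} ends; there it is posed in the whole space. The natural viscous solutions for this problem are weak solutions. For degenerate viscosities, the weak formulation rests on the energy and on the bound for $\nabla\rho^{\delta-1/2}$ discovered by Bresch and Desjardins (B-D) \cite{BD}. Under the B-D relation $\lambda=2(\rho\mu'-\mu)$, global weak solutions were constructed in \cite{LX,VY,BVY}, following the compactness theorem of Mellet and Vasseur \cite{MV}. We are thus led to ask:
\begin{quote}
Which solutions of \eqref{EU} are limits of finite-energy weak solutions of \eqref{NS}?
\end{quote}

We answer this question completely on the torus for $\delta>1$ and $1<\gamma\le5/3$. The limits are exactly the dissipative solutions of \eqref{EU}, a class introduced in \cite{BFH} that contains all entropy solutions. The energy equality and the B-D regularity therefore exclude no entropy solution. For a dense set of data this remains true when the initial data are kept fixed as $\epsilon\to0$.

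The closest earlier results concern viscous solutions outside the energy class. Buckmaster and Vicol \cite{BV} showed that H\"older continuous solutions of the incompressible Euler equations are limits of weak Navier--Stokes solutions, and asked what happens for Leray--Hopf solutions. Li, Qu, Zeng and Zhang \cite{LQZZ} proved a compressible analogue with fractional shear viscosity. Huang and Zhou \cite{HZ} constructed non-unique distributional solutions of the compressible system with constant viscosities; like us, they write the error as the divergence of a positive tensor. None of these constructions yields the energy inequality. Our solutions have finite dissipation and satisfy the energy equality.

We use convex integration as developed by De Lellis and Sz\'ekelyhidi \cite{DS}, the Mikado flows and Lagrangian phases of Daneri and Sz\'ekelyhidi \cite{DaS}, and their concentrated versions \cite{BV,MS}. The idea of turning a strict subsolution into a dense set of special initial data comes from \cite{SW,CVY}. The new ingredient is to lower the density around the Mikado flows. When $\delta>1$, this removes their viscous cost and leaves their Reynolds stress unchanged.

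\section{Main results}

In this section we fix the notions of solution and state the theorems. We write
\[
Q=[0,\infty)\times\Omega,\qquad |f|_p=\|f\|_{L^p(\Omega)},\qquad \int f=\langle f\rangle=\int_\Omega f\,{\rm d}x,\qquad m=\rho u .
\]
Inequalities between symmetric matrices are meant in the sense of quadratic forms. The energy of a pair $U=(\rho,m)$ is
\[
E(U)=\int\Big(\frac{|m|^2}{2\rho}+\frac{P(\rho)}{\gamma-1}\Big),
\]
where $|m|^2/\rho$ is $0$ if $m=0$, and $+\infty$ if $\rho=0\ne m$. The \emph{energy space} $\X$ consists of the pairs with $\rho\ge0$ and finite energy, with the distance $|\rho-\rho'|_\gamma+|m/\sqrt\rho-m'/\sqrt{\rho'}|_2$.

\subsection{Weak solutions and inviscid limits}

\begin{definition}[Weak solution of the viscous flow]\label{dNS}
A pair $(\rho,u)$ is a weak solution of \eqref{NS} with initial value $U\in\X$ if the following hold.
\begin{itemize}
\item[(A)] For every $T>0$,
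\[
\rho\in L^\infty(0,T;L^\gamma),\quad \sqrt\rho\,u\in L^\infty(0,T;L^2),\quad \rho^{\delta-\frac12}\in L^\infty(0,T;H^1),
\]
and there is $G\in L^2(Q)$, which stands for $\rho^{\delta/2}\nabla u$, such that
\begin{equation}\label{Gdef}
\rho^{\frac\delta2}G=\nabla\big(\rho^{\delta-\frac12}\sqrt\rho\,u\big)-\frac{2\delta}{2\delta-1}\sqrt\rho\,u\otimes\nabla\rho^{\delta-\frac12}.
\end{equation}
\item[(B)] The system \eqref{NS}, with $\mathbb T=\epsilon\rho^{\delta/2}\SSS(G)$ and initial value $U$, holds in the sense of distributions on $Q$.
\item[(C)] With $E(t)=E((\rho,m)(t))$ and $D(t)=\epsilon\int_0^t\!\int\SSS(G):G$,
\[
E(t)+D(t)\le E(U)\qquad\text{for a.e. }t>0 .
\]
\end{itemize}
We call the solution \emph{balanced} if, in addition, $\rho$ is bounded and positive a.e.,
\[
\sqrt\rho\in C([0,\infty);H^1),\qquad \sqrt\rho\,u\in C([0,\infty);L^2),
\]
and $E(t)+D(t)=E(U)$ for every $t\ge0$.
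\end{definition}

Identity \eqref{Gdef} is the usual way to define the degenerate viscous stress \cite{MV,LX,BVY}. For a balanced solution $\nabla\rho^a\in L^\infty(0,T;L^2)$ for all $a\ge\frac12$, so every quantity in the B-D estimate is finite on bounded time intervals.

\begin{definition}[Solutions of the inviscid flow]\label{dEU}
A pair $V=(\rho,m)$, weakly continuous from $[0,\infty)$ to $L^\gamma\times L^{2\gamma/(\gamma+1)}$ with $V(0)\in\X$, is a \emph{dissipative solution} of \eqref{EU} if there is a weakly-$*$ measurable family of positive semidefinite matrix-valued measures $\mathfrak R(t)$ on $\Omega$ such that
\[
\rho_t+\dv m=0,\qquad m_t+\dv\big(\F(\rho,m)+\mathfrak R\big)=0
\]
in the sense of distributions, and
\[
H(t):=E(V(t))+\tfrac12\tr\mathfrak R(t)(\Omega)\le E(V(0))\qquad\text{for a.e. }t>0 .
\]
It is an \emph{admissible weak solution} if $\mathfrak R=0$ and $E(V(t))$ agrees a.e. with a non-increasing function.
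\end{definition}

Every entropy solution, that is, every weak solution satisfying the local energy inequality up to $t=0$, is an admissible weak solution.

\begin{definition}[Inviscid limit]\label{dIL}
A weakly continuous pair $V$ with $V(0)\in\X$ is an \emph{inviscid limit} if there are $\epsilon_n\to0$ and weak solutions $(\rho_n,u_n)$ of \eqref{NS} with $\epsilon=\epsilon_n$ such that the initial values converge to $V(0)$ in $\X$, $(\rho_n,m_n)\to V$ in the sense of distributions, and
\begin{equation}\label{BDb}
\sup_n\ \epsilon_n\big\|\nabla\rho_n^{\delta-\frac12}\big\|_{L^\infty(0,T;L^2)}<\infty\qquad\text{for every }T>0 .
\end{equation}
\end{definition}

Condition \eqref{BDb} is the uniform bound that the B-D estimate provides.

\subsection{Global-in-time inviscid limit}

\begin{theorem}[Description of the inviscid limits]\label{T1}
Assume \eqref{par} and $\gamma\le\frac53$.
\begin{itemize}
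\item[(i)] A pair $V$ is an inviscid limit if and only if it is a dissipative solution of \eqref{EU}. For every dissipative solution $V$ there are balanced weak solutions $(\rho^\epsilon,u^\epsilon)$ of \eqref{NS}, for all small $\epsilon$, whose initial values converge to $V(0)$ in $\X$ and which satisfy, for all $t\ge0$ and $T>0$,
\begin{equation}\label{conv}
\big|(\rho^\epsilon,m^\epsilon)(t)-V(t)\big|_1\to0,\qquad
\epsilon\sup_{[0,T]}\big|\nabla(\rho^\epsilon)^{\delta-\frac12}\big|_2\to0 .
\end{equation}
\item[(ii)] If $V$ is an admissible weak solution, these solutions can be chosen so that, for a.e. $t>0$,
\begin{equation}\label{strong}
(\rho^\epsilon,m^\epsilon)(t)\to V(t)\ \text{ in }\X,\qquad D^\epsilon(t)\to E(V(0))-E(V(t)).
\end{equation}
\end{itemize}
\end{theorem}

In Theorem \ref{T1} the viscous data depend on $\epsilon$, as they do in \cite{GLZ,CP,KV,CCVW}. For a dense set of data this freedom is not needed.

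\begin{theorem}[Fixed initial data]\label{T2}
Assume \eqref{par} and $\gamma\le\frac53$. There is a dense set $\mathcal W\subset\X$ with the following properties. For every $U\in\mathcal W$ there is $\epsilon_0>0$ such that:
\begin{itemize}
\item[(i)] For every dissipative solution $V$ with $V(0)=U$, there are balanced weak solutions $(\rho^\epsilon,u^\epsilon)$, $0<\epsilon\le\epsilon_0$, all with initial value $U$, that satisfy \eqref{conv}.
\item[(ii)] The set of these $V$ is convex. It contains an energy-conserving weak solution of \eqref{EU}, and also a pair that is not a weak solution of \eqref{EU}.
\end{itemize}
In particular, the datum $U$ has a continuum of inviscid limits, and for all small $\epsilon$ it has more than one global balanced weak solution.
\end{theorem}

\subsection{Larger adiabatic exponents}
The definitions above make sense on a finite time interval.

\begin{theorem}\label{T3}
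Assume \eqref{par}. Let $V=(\rho,m)$ be an admissible weak solution of \eqref{EU} on $[0,T')$, and let $T<T'$. If $\gamma>\frac53$, assume also that $\rho\in C([0,T');L^\gamma)$. Then there are balanced weak solutions of \eqref{NS} on $[0,T]$, for all small $\epsilon$, whose initial values converge to $V(0)$ in $\X$ and which satisfy \eqref{conv} and \eqref{strong} on $[0,T]$.
\end{theorem}

\begin{remark}
A dissipative solution coincides with a Lipschitz solution of positive density and the same data for as long as the latter exists \cite{BFH}. Thus Theorem \ref{T1} agrees with the convergence theorems for smooth flows. It shows that, in the class of Definition \ref{dNS}, vanishing viscosity imposes no further constraint on the limit.
\end{remark}

\begin{remark}
Our viscous solutions are not obtained from the approximation schemes of \cite{LX,VY,BVY}. We do not claim for them the Mellet--Vasseur bound on $\int\rho|u|^2\log(1+|u|^2)$, a local energy inequality, or the B-D entropy inequality with sharp constants. The theorems show that a selection principle for \eqref{NS} must use information beyond Definition \ref{dNS}, for instance of this kind. We do not treat limits of classical solutions, the whole space, two dimensions, or $\delta\le1$.
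\end{remark}

\subsection{Outline}
Section 3 reformulates \eqref{NS} in terms of subsolutions and explains the strategy. Section 4 contains the perturbation step, and Section 5 iterates it to produce global weak solutions with a common initial value. Section 6 approximates dissipative solutions by subsolutions and proves Theorems \ref{T1}--\ref{T3}. The two results that we quote, and one elementary lemma, are stated in the appendix.

\section{Reformulation and main strategies}

In this section we introduce the relaxed system and the quantities tracked in the iteration. From now on $\epsilon=0$ is also allowed.

\subsection{Reformulation}
For smooth $\rho>0$ and $u$, put
\[
F^\epsilon(\rho,u)=m_t+\dv\big(\F(\rho,m)-\epsilon\rho^\delta\SSS(\nabla u)\big),\qquad G=\rho^{\delta/2}\nabla u .
\]
A \emph{subsolution with viscosity} $\epsilon\in[0,1]$ is a smooth triple $Z=(\rho,u,R)$ on $Q$, with $\rho>0$ and $R$ symmetric, such that
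\begin{equation}\label{sub}
\rho_t+\dv m=0,\qquad F^\epsilon(\rho,u)=-\dv R,\qquad R\ge0 .
\end{equation}
Its initial value is $(\rho,m)(0)$. We define $E(t)$ and $D(t)$ as in Definition \ref{dNS}.

An indexed family of subsolutions, whose viscosities may differ, is \emph{bounded} if:
\begin{itemize}
\item $1/\rho$, and each space-time derivative (including order zero) of $\rho,u,R$, is bounded on $Q$ uniformly over the family;
\item there is a common $T_*$ such that $\nabla u=0$ for $t\ge T_*$.
\end{itemize}

\subsection{The energy deficit}
Fix a number $E_*$, which will be the initial energy of the solutions we construct. The \emph{deficit} of a subsolution is
\[
g(t)=E_*-E(t)-D(t).
\]
A bounded family is \emph{strict, with gap $s>0$,} if all its members have the same initial value and satisfy
\begin{equation}\label{gap}
\frac12\int\tr R(t)\le g(t)-s\qquad\text{for all }t\ge0 .
\end{equation}
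The union of two strict families with the same initial value is strict. We measure the distance between subsolutions by
\begin{align*}
\dist^0_T(Z,Z')&=\sup_{[0,T]}\Big(\|\sqrt\rho-\sqrt{\rho'}\|_{H^1}+|\rho-\rho'|_1+|m-m'|_1\Big),\\
\dist_T(Z,Z')&=\dist^0_T(Z,Z')+\|G-G'\|_{L^2(Q)} .
\end{align*}

\subsection{Main strategies}
We want to drive $g$ to zero. By \eqref{gap} this removes $R$ and gives the energy equality at the same time. As usual, $R$ is replaced by the Reynolds stress of an oscillating velocity $w$. There are three difficulties.

First, oscillations dissipate energy. We place them in a region where the density has been multiplied by a small number $\kappa$, and take $w$ of size $\kappa^{-1/2}$. Then $\rho\,w\otimes w$ has size one, while
\[
\rho w\sim\kappa^{1/2},\qquad \rho^\delta\nabla w\sim\kappa^{\delta-1/2},\qquad \rho^\delta|\nabla w|^2\sim\kappa^{\delta-1}.
\]
Since $\delta>1$, we can fix the geometry first and then let $\kappa\to0$.

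Second, lowering the density must not destroy the $H^1$ bound for $\sqrt\rho$. We lower it only near finitely many closed curves that move with the flow. Curves have zero $H^1$ capacity in three dimensions, so the change in $\sqrt\rho$ is small in $H^1$.

Third, the pressure is not a free unknown, so every new error must be the divergence of a \emph{positive} tensor of small trace. Lemma \ref{Lpos} provides such a tensor for forces that oscillate and are evenly spread, no matter how concentrated they are at small scales.

\section{Reduction of the stress}

This section contains the perturbation step. Only \eqref{par} is assumed. For a vector field $f$ let $\Delta v=f-\langle f\rangle$ and
\[
\mathcal Rf=\nabla v+\nabla v^\top-(\dv v)\I .
\]
Then $\dv\mathcal Rf=f-\langle f\rangle$ and $|\mathcal Rf|_\infty\le C|f|_\infty$.

\subsection{A positive anti-divergence}
Fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ with $\int_{\R^3}z\otimes z\,\varphi(z)\,{\rm d}z=\I$, and set
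\[
K_\ell f(x)=\int_{\R^3}\varphi(z)\,(z\otimes z)f(x-\ell z)\,{\rm d}z,\qquad 0<\ell\le1 .
\]

\begin{lemma}\label{Lpos}
Let $f$ be a smooth vector field on $Q$ with bounded derivatives and $\int f=0$ for all $t$. For $0<\ell\le1$ and $\nu>0$ there is a smooth symmetric $S\ge0$ with $\dv S=f$ and
\begin{equation}\label{pos1}
\sup_t\int\tr S\le C\ell\sup_Q\int_{B_1}|f(t,x-\ell z)|\,{\rm d}z+C\sup_Q|K_\ell f|+\nu ,
\end{equation}
where $C$ is absolute. The derivatives of $S$ are bounded in terms of $\ell$, $\nu$ and the derivatives of $f$. In particular, $\ell=1$ gives
\begin{equation}\label{pos2}
\sup_t\int\tr S\le C\sup_t|f|_1+\nu .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar f=(|f|^2+\nu_1^2)^{1/2}$ with $\nu_1>0$ small, and $h(x,z)=\bar f(x)+z\cdot f(x)$. Then $h\ge0$ for $|z|\le1$, so
\[
S_0(x)=\ell\int_{\R^3}\int_0^1\varphi(z)\,z\otimes z\;h(x-\sigma\ell z,z)\,{\rm d}\sigma\,{\rm d}z\ge0 .
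\]
Write $z\varphi(z)=-\nabla\varphi_1(z)$ with $0\le\varphi_1\in C_c^\infty(B_1)$, and put
\[
\pi(x)=\ell\int_{\R^3}\varphi_1(z)\bar f(x-\ell z)\,{\rm d}z .
\]
Integrating in $\sigma$ gives
\[
\dv S_0=\int_{\R^3}\varphi(z)\,z\,\big(h(x,z)-h(x-\ell z,z)\big)\,{\rm d}z=f-K_\ell f+\nabla\pi .
\]
Since $K_\ell f$ has zero mean, we can take
\[
S=S_0-\pi\I+\mathcal RK_\ell f+c\,\I,\qquad c=\sup_Q\pi+\sup_Q|\mathcal RK_\ell f| .
\]
Finally $\int\tr S_0\le C\ell|\bar f|_1$, and \eqref{pos1} follows for small $\nu_1$.
\end{proof}

\subsection{Normalization of the stress}
The next lemma makes $R(0)$ the same for all members of a family. It also makes $R$ account for almost the whole deficit.

\begin{lemma}\label{Lnorm}
Consider a strict family with gap $s$ and initial value $U$, and let $\eta>0$. Its members can be modified, keeping their viscosities and initial value, so that $(\rho,u)$ changes only for $t\le\eta$ and by at most $\eta$ in $L^\infty_tC^1_x$, the family stays bounded, and the new members satisfy
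\begin{equation}\label{norm}
\frac12\int\tr R(t)=g(t)-\frac s2\quad(t\ge0),\qquad R(0)=\frac23\Big(E_*-E(U)-\frac s2\Big)\I .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu>0$. Choose a smooth $\Phi$ on $[0,\infty)$, vanishing on $[2,\infty)$, with
\[
\Phi(0)=\dot\Phi(0)=0,\qquad \ddot\Phi(0)=1,\qquad -\nu\le\ddot\Phi\le1 .
\]
To do so, let $\ddot\Phi$ be a narrow bump at the origin plus a correction supported in $[1,2]$ that cancels its zeroth and first moments. The correction is small when the bump is narrow.

Let $F_0=-\dv R(0)$ and, for small $\tau>0$,
\[
\tilde\rho=\rho+\tau^2\Phi(t/\tau)\dv F_0,\qquad \tilde m=m-\tau\dot\Phi(t/\tau)F_0 .
\]
The continuity equation and the initial value are preserved. The flux $\F-\epsilon\rho^\delta\SSS(\nabla u)$ changes by a symmetric tensor $B$ with $|B|\le C_\nu\tau$, and $B$ vanishes at $t=0$ and for $t\ge2\tau$. Hence the momentum equation in \eqref{sub} holds with
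\[
\tilde R=R-\ddot\Phi(t/\tau)R(0)-B+\nu\I .
\]
For $t\le2\tau$ we have $R(t)-\ddot\Phi R(0)\ge R(t)-R(0)\ge-C\tau$. So, for small $\tau$,
\[
\tilde R\ge0,\qquad \tilde R(0)=\nu\I,\qquad \int\tr\tilde R\le\int\tr R+C\nu,\qquad |\tilde g-g|\le\nu,
\]
with $C$ independent of $\nu$. For small $\nu$, \eqref{gap} shows that
\[
\varpi(t)=\frac23\Big(\tilde g-\frac s2-\frac12\int\tr\tilde R\Big)\ge0 .
\]
The stress $\tilde R+\varpi(t)\I$ satisfies \eqref{norm}.
\end{proof}

\subsection{Dilute channels and jets}
A \emph{cut-off} is a function $\theta\in C_c^\infty([0,\infty);[0,1])$ with $\theta(0)=1$.

\begin{proposition}\label{Pjet}
Consider a bounded family whose members have the same initial value and the same $R(0)$. Assign to each member a cut-off $\theta$ from a finite list, and let $\eta,T>0$. Then each member $Z$ can be replaced by a subsolution $Z'$ with the same viscosity, so that the new family is bounded, has a common initial value, and satisfies:
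\begin{itemize}
\item[(a)] $\dist_T(Z,Z')\le\eta$, $\sup\rho'\le\sup\rho$, and $|D'(t)-D(t)|\le\eta$ for all $t$;
\item[(b)] for all $t$,
\[
\Big|E'-E-\frac{\theta^2}2\int\tr R\Big|\le\eta,\qquad \int\tr R'\le(1-\theta^2)\int\tr R+\eta ;
\]
\item[(c)] $|\sqrt{\rho'}u'-\sqrt\rho\,u|_2\le\theta\big(\int\tr R\big)^{1/2}+\eta$ for $t\le T$.
\end{itemize}
\end{proposition}

\begin{proof}
Enlarge $T$ so that $T\ge T_*$ and all cut-offs vanish for $t\ge T$. We use four parameters, the same for all members and chosen in this order: $\nu$ small, an integer $N$ large, $r$ small, and $\kappa$ small. Constants $C$ depend only on the family, the cut-offs and $\nu$. The symbol $o(1)$ denotes a quantity that tends to zero, for fixed $\nu$ and $N$, when first $\kappa\to0$ and then $r\to0$. All estimates are uniform over the family and, unless stated otherwise, over $t\ge0$.

\textbf{Step 1:} Labels and amplitudes. Let $Y$ solve
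\[
Y_t+u\cdot\nabla Y=0,\qquad Y(0,x)=x,
\]
and put $J=\det\nabla Y$. Since $\nabla u=0$ for $t\ge T_*$, the diffeomorphisms $Y(t,\cdot)$ and their inverses have uniformly bounded space-time derivatives. To a field $b(t,y)$ with $\dv_yb=0$ we associate
\begin{equation}\label{piola}
W=J(\nabla Y)^{-1}b(t,Y).
\end{equation}
Piola's identity and the chain rule give
\begin{equation}\label{piola2}
\dv W=0,\qquad W\cdot\nabla\big[\phi(Y)\big]=J\,(b\cdot\nabla_y\phi)(Y).
\end{equation}
The matrices $\rho J^{-2}\nabla Y(R+\nu\I)\nabla Y^\top$ lie in a fixed compact set of positive definite matrices. Let $e_j$ and $\Gamma_j$ be given by Lemma \ref{Lgeo} for this set, and define $a_j(t,y)$ by
\[
a_j(t,Y)=\theta(t)\,\Gamma_j\big(\rho J^{-2}\nabla Y(R+\nu\I)\nabla Y^\top\big).
\]
Then
\begin{equation}\label{amp}
\sum_j\frac{J^2}{\rho}\,a_j^2(t,Y)\,(\nabla Y)^{-1}e_j\otimes(\nabla Y)^{-1}e_j=\theta^2(R+\nu\I).
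\end{equation}

\textbf{Step 2:} The channels. Choose pairwise disjoint closed lines in $\Omega$ with directions $e_j$; generic translates will do. Let $d_j$ be the distance to the $j$-th line and $d=\min_jd_j$. Fix a smooth $\Xi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\xi=\Xi\Big(\frac{\log d}{\log r}\Big),\qquad \zeta=\sqrt\kappa+(1-\sqrt\kappa)\,\xi(NY),\qquad \hat\rho=\zeta^2\rho .
\]
Thus $\xi=1$ where $d\ge r$, and $\xi=0$ on the cores $\{d\le r^2\}$. Moreover,
\[
\int|\nabla\xi|^2\le\frac C{|\log r|^2}\int_{r^2}^r\frac{{\rm d}\sigma}\sigma=\frac C{|\log r|},
\]
and therefore
\begin{equation}\label{cap}
\|1-\zeta\|_{H^1}=o(1).
\end{equation}
Since $\zeta$ is transported by $u$, the pair $(\hat\rho,u)$ solves the continuity equation. Also
\begin{align*}
F^\epsilon(\hat\rho,u)-F^\epsilon(\rho,u)={}&(\zeta^2-1)\rho(u_t+u\cdot\nabla u)+\nabla\big((\zeta^{2\gamma}-1)P(\rho)\big)\\
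&-\epsilon\dv\big((\zeta^{2\delta}-1)\rho^\delta\SSS(\nabla u)\big).
\end{align*}
As $0<\zeta\le1$, \eqref{cap} gives
\begin{equation}\label{hole}
|F^\epsilon(\hat\rho,u)-F^\epsilon(\rho,u)|_1=o(1).
\end{equation}

\textbf{Step 3:} The jets. Let $\Psi_j=c_j\,\Xi(2d_j/r^2)\,n_j$, where $n_j$ is a constant unit vector orthogonal to $e_j$, and let $\psi_j=\dv\Psi_j$. By scaling, $c_j$ can be chosen independently of $r$ so that $\int\psi_j^2=1$. The field $\Psi_j$ is supported in $\{d_j\le r^2\}$, and
\[
e_j\cdot\nabla\Psi_j=0,\qquad |\nabla^k\Psi_j|\le Cr^{-2k}\quad(k=0,1,2).
\]
Define
\[
b=\frac1N\sum_j\dv_y\Big(a_j\,(e_j\otimes\Psi_j-\Psi_j\otimes e_j)(Ny)\Big)=b_p+b_c,
\]
where
\[
b_p=\sum_ja_j\psi_j(Ny)e_j,\qquad
b_c=\frac1N\sum_j\Big((\Psi_j(Ny)\cdot\nabla a_j)e_j-(e_j\cdot\nabla a_j)\Psi_j(Ny)\Big).
\]
Being the divergence of an antisymmetric matrix, $b$ is divergence free. Let $W$ be given by \eqref{piola}.

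Put $\Theta(y)=r^{-4}\mathbf 1_{\{d\le r^2\}}(Ny)$. Its average over each period cell, of side $1/N$, is at most $C$. The terms with different $j$ have disjoint supports, and on the $j$-th support
\[
|b_p|+|e_j\cdot\nabla b|\le Cr^{-2},\qquad |b_c|\le C/N,\qquad |\nabla b|\le CNr^{-4}.
\]
Consequently
\begin{equation}\label{bb}
|b|^2+|b\cdot\nabla b|\le C\Theta,\qquad |b\otimes b-b_p\otimes b_p|\le C\Theta/N .
\end{equation}

Consider the oscillation error
\[
\mathcal O=\frac{W\otimes W}\rho-\theta^2(R+\nu\I).
\]
By \eqref{piola2} we have $\dv(W\otimes W/\rho)=W\cdot\nabla(W/\rho)$, so \eqref{piola2} and \eqref{bb} give $|\dv\mathcal O|\le C(1+\Theta(Y))$. Since $Y$ is uniformly bi-Lipschitz,
\begin{equation}\label{spread}
\sup_Q\int_{B_1}|\dv\mathcal O(t,x-\ell z)|\,{\rm d}z\le C\qquad\text{for }1/N\le\ell\le1 .
\end{equation}
By \eqref{amp} and \eqref{bb}, $\mathcal O$ differs by at most $C\Theta(Y)/N$ from $\sum_jB_j\,(\psi_j^2(NY)-1)$, where the tensors $B_j$ are bounded in $C^1_x$ independently of $N$ and $r$. The function $\psi_j^2(Ny)-1$ has mean zero on each period cell, and its absolute value has mean at most $2$. Changing variables to $y$ and freezing the smooth factors on each cell, we get
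\begin{equation}\label{weak}
\Big|\int\mathcal O:\phi\Big|\le\frac CN\|\phi\|_{C^1}\qquad\text{for every tensor }\phi\in C^1(\Omega).
\end{equation}
In particular $|K_\ell\dv\mathcal O|\le C\ell^{-5}/N$. Apply Lemma \ref{Lpos} with $\ell=N^{-1/6}$, using \eqref{spread}. It gives $S_2\ge0$ with
\begin{equation}\label{S2}
\dv S_2=-\dv\mathcal O,\qquad \int\tr S_2\le CN^{-1/6}+\nu .
\end{equation}
This bound does not depend on $r$ or $\kappa$.

\textbf{Step 4:} The new velocity. Set
\[
\hat u=u+w,\qquad w=\frac{W}{\sqrt\kappa\,\rho}.
\]
On the support of $W$ we have $\hat\rho=\kappa\rho$. Therefore
\begin{equation}\label{scal}
\hat\rho w=\sqrt\kappa\,W,\qquad \sqrt{\hat\rho}\,w=\frac W{\sqrt\rho},\qquad
\hat\rho^{\frac\delta2}\nabla w=\kappa^{\frac{\delta-1}2}\rho^{\frac\delta2}\nabla\frac W\rho .
\end{equation}
Since $\dv W=0$, the pair $(\hat\rho,\hat u)$ solves the continuity equation. Expanding the momentum equation gives
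\[
F^\epsilon(\hat\rho,\hat u)=-\dv\big((1-\theta^2)R\big)+\dv\mathcal O+f_1,
\]
where
\begin{align*}
f_1={}&F^\epsilon(\hat\rho,u)-F^\epsilon(\rho,u)+\sqrt\kappa\,\big(W_t+\dv(W\otimes u+u\otimes W)\big)\\
&-\epsilon\kappa^{\delta-\frac12}\dv\big(\rho^\delta\SSS(\nabla(W/\rho))\big).
\end{align*}
The field $W$ does not depend on $\kappa$ and vanishes for $t\ge T$. Since $\delta>1$, \eqref{cap}, \eqref{hole} and \eqref{scal} imply
\begin{equation}\label{small}
|f_1|_1+\|\sqrt{\hat\rho}-\sqrt\rho\|_{H^1}+|\hat\rho-\rho|_1+|\hat m-m|_1+\|\hat G-G\|_{L^2(Q)}=o(1).
\end{equation}
Moreover,
\begin{equation}\label{ener}
\Big|\sqrt{\hat\rho}\,\hat u-\sqrt\rho\,u-\frac W{\sqrt\rho}\Big|_2=o(1),\qquad
\hat E-E=\frac12\int\frac{|W|^2}\rho+o(1),
\end{equation}
and \eqref{weak} with $\phi=\I$ gives
\begin{equation}\label{ener2}
\Big|\int\frac{|W|^2}\rho-\theta^2\int\tr R\Big|\le3\nu+\frac CN .
\end{equation}

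\textbf{Step 5:} Conservation of momentum. The force $f_1$ need not have zero mean; indeed $\int f_1=\frac{\rm d}{{\rm d}t}\int\hat m$. We correct this by a change of frame. Define $z(t)\in\R^3$ by
\[
z(0)=0,\qquad \dot z(t)=-\frac{\int\hat m(t)-\int\hat m(0)}{\int\hat\rho}.
\]
Since $\int m$ is constant, \eqref{small} shows that $|\dot z|+|\ddot z|=o(1)$, and that $|z|=o(1)$ on $[0,T]$. The field $f_1+\hat\rho\ddot z$ has zero mean. By \eqref{pos2} there is $S_1\ge0$ with
\[
\dv S_1=-f_1-\hat\rho\ddot z,\qquad \int\tr S_1\le o(1)+\nu .
\]
Set
\[
(\rho',u',R')(t,x)=\big(\hat\rho,\ \hat u+\dot z,\ (1-\theta^2)R+S_1+S_2\big)(t,x-z(t)).
\]
Then $F^\epsilon(\rho',u')$ is the translate of $F^\epsilon(\hat\rho,\hat u)+\hat\rho\ddot z$, so $Z'$ is a subsolution. Also $\nabla u'=0$ for $t\ge T$. For fixed parameters the new family is bounded.

The translation preserves all the norms involved, and on $[0,T]$ it changes the \emph{old} functions by $o(1)$. Thus (a)--(c) follow from \eqref{S2}--\eqref{ener2} by choosing $\nu,N,r,\kappa$ in this order.

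At $t=0$ we have $Y=x$, $\theta=1$ and $z=\dot z=0$. Hence $(\rho',m')(0)$ is determined by $(\rho,m)(0)$, $R(0)$ and the parameters, and is the same for all members.
\end{proof}

\subsection{Prescribing the dissipation}
A channel can also dissipate any prescribed amount of energy. This is needed only for \eqref{strong}.

\begin{lemma}\label{Ldis}
Let $\{Z\}$ be a bounded family with one member, of viscosity $\epsilon>0$. Let $0\le\mathfrak d\in L^1(0,\infty)$ and $\eta,T>0$. There is a bounded family $\{Z'\}$ with the same viscosity such that $\dist^0_T(Z,Z')\le\eta$, $\sup\rho'\le\sup\rho$ and, for all $t$,
\[
|E'-E|\le\eta,\qquad \int\tr R'\le\int\tr R+\eta,\qquad \Big|D'(t)-D(t)-\int_0^t\mathfrak d\Big|\le\eta .
\]
\end{lemma}

\begin{proof}
By approximation we may assume $\mathfrak d=a^2$ with $a\in C_c^\infty([0,\infty))$. Carry out Step 2 above with $N=1$ and one line in the direction $e=(1,0,0)^\top$. Let $\psi(y_2,y_3)\not\equiv0$ be smooth and supported in its core. For a function $a_0(t)$ independent of $\kappa$, put
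\[
b=a_0(t)\psi(y)\sin(2\pi ky_2)\,e,\qquad w=\frac{W}{\kappa^{\delta/2}k\,\rho},\qquad k=\big\lceil\kappa^{\frac14-\frac\delta2}\big\rceil ,
\]
with $W$ given by \eqref{piola}. Let $\hat u=u+w$. For fixed $r$ and $\kappa\to0$, the field $n=\hat\rho w$ is divergence free, $n=O(\kappa^{3/4})$, and $\hat\rho|w|^2=O(\kappa^{1/2})$.

The new terms in the momentum equation are
\begin{align*}
(n_t+u\cdot\nabla n)+n\dv u+n\cdot\nabla u&=O(\kappa^{3/4}),\\
n\cdot\nabla w&=O(\kappa^{1/2}),\\
\epsilon\dv\big(\hat\rho^\delta\SSS(\nabla w)\big)&=O(\kappa^{\delta/2}k)=O(\kappa^{1/4}).
\end{align*}
In the first line no factor $k$ appears because $Y$ is transported. In the second none appears because $b\cdot\nabla b=0$. Together with \eqref{hole}, this gives $F^\epsilon(\hat\rho,\hat u)=-\dv R+f_1$ with $|f_1|_1=o(1)$. Step 5, with $\theta=0$ and $S_2=0$, now produces a subsolution $Z'$.

It remains to compute the dissipation. Let $M=J\rho^{-1}(\nabla Y)^{-1}e\otimes\nabla Y_2$. Then
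\[
\hat\rho^{\frac\delta2}\nabla w=2\pi a_0\,\rho^{\frac\delta2}\psi(Y)\cos(2\pi kY_2)\,M+O(1/k),
\]
while $\hat\rho^{\delta/2}\nabla u=O(\kappa^{\delta/2})$ on the support of $w$. Hence
\[
D'(t)-D(t)=\int_0^ta_0^2\,\mathfrak q+o(1),\qquad \mathfrak q(t)=2\pi^2\epsilon\int\rho^\delta\psi^2(Y)\,\SSS(M):M .
\]
The matrix $M$ has rank one and $\alpha+\beta>0$, so $\SSS(M):M\ge\alpha|M|^2>0$. Thus $\mathfrak q$ is smooth, positive and independent of $\kappa$. Take $a_0=a/\sqrt{\mathfrak q}$.
\end{proof}

\section{Global weak solutions with a common initial value}

In this section we iterate the results of Section 4. Again only \eqref{par} is assumed.

\subsection{One stage}

\begin{lemma}\label{Lstage}
Consider a strict family with gap $s$. Assign to each member a cut-off $\theta$ from a finite list, and let $\eta,T>0$. Each member $Z$ can be replaced by a subsolution $Z'$ with the same viscosity, so that the new family is strict and
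\begin{gather}
\dist_T(Z,Z')\le\eta,\qquad \sup\rho'\le\sup\rho+\eta,\label{st1}\\
g'(t)\le s\quad\text{whenever }\theta(t)=1,\label{st2}\\
|\sqrt{\rho'}u'-\sqrt\rho\,u|_2\le2\theta\sqrt g+\eta\quad\text{for }t\le T .\label{st3}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma \ref{Lnorm} and then Proposition \ref{Pjet}, with small tolerances, the second being $\eta_1\le s/16$. Let $k(t)=\frac12\int\tr R(t)$ for the normalized subsolution. By \eqref{norm} its deficit is $k+s/2$, and $k\le g$ if the first tolerance is small. Parts (a) and (b) of the proposition give
\[
\Big|g'-\frac s2-(1-\theta^2)k\Big|\le2\eta_1,\qquad \frac12\int\tr R'\le(1-\theta^2)k+\eta_1 .
\]
So the new family has gap $s/4$, and \eqref{st2} holds. Parts (a) and (c) give \eqref{st1} and \eqref{st3}.
\end{proof}

\subsection{The iteration}\label{scheme}
Start from a non-empty strict family $\mathcal F_0$. One of its members may be declared \emph{passive}; all other members, including those added later, are \emph{active}. At stage $q=0,1,2,\dots$ we have a strict family $\mathcal F_q$ with initial value $U_q$, and we proceed as follows.
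\begin{enumerate}
\item We may enlarge $\mathcal F_q$ by any strict family with initial value $U_q$. Let $s_q\le4^{-q}$ be a gap of the enlarged family.
\item We choose $T_q\ge\max\{q+2,T_{q-1}\}$, with $T_{-1}=0$, and a tolerance
\begin{equation}\label{sig}
0<\sigma_q\le2^{-q}\min\{1,\inf\sqrt\rho\},
\end{equation}
where the infimum is over $Q$ and over the enlarged family.
\item We obtain $\mathcal F_{q+1}$ from Lemma \ref{Lstage} with $s=s_q$, $T=T_q$ and
\[
\eta=\eta_q=2^{-q-1}\min_{p\le q}\sigma_p .
\]
Active members receive a cut-off equal to $1$ on $[0,T_q]$. The passive member receives a cut-off supported in $[0,1)$.
\end{enumerate}
Note that $\sum_{p\ge q}\eta_p\le\sigma_q$.

\begin{proposition}\label{Piter}
Whatever choices are made, $U_q$ converges in $\X$ to some $U_\infty$, with
\[
E(U_\infty)=E_*,\qquad |U_\infty-U_q|_1\le\sigma_q .
\]
Let $Z$ be an active member of the enlarged family $\mathcal F_q$, with viscosity $\epsilon$. Its successors converge to a pair $Z_\infty=(\rho_\infty,u_\infty)$ with initial value $U_\infty$, and
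\begin{equation}\label{close}
\dist_{T_q}(Z,Z_\infty)\le\sigma_q,\qquad \sup\rho_\infty\le\sup\rho+\sigma_q .
\end{equation}
This pair is a balanced weak solution of \eqref{NS} if $\epsilon>0$, and an energy-conserving weak solution of \eqref{EU} if $\epsilon=0$.
\end{proposition}

\begin{proof}
Let $Z_p\in\mathcal F_p$, $p>q$, be the successors of $Z$. By \eqref{st1}, the densities are uniformly bounded and the sequence is Cauchy for every $\dist_T$. The limit satisfies \eqref{close}. By \eqref{st2} and \eqref{gap},
\begin{equation}\label{gp}
0\le\frac12\int\tr R_p\le g_p\le4^{1-p}\qquad\text{on }[0,T_{p-1}].
\end{equation}
Together with \eqref{st3}, this shows that $\sqrt{\rho_p}\,u_p$ is Cauchy in $C([0,T];L^2)$ for every $T$. The same bounds hold at $t=0$ for any member, active or passive, and give the statements on $U_q$.

For $t\le T_p$, \eqref{sig} gives
\[
|\sqrt{\rho_\infty}-\sqrt{\rho_p}|_2\le\sigma_p\le2^{-p}\inf\sqrt{\rho_p}.
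\]
So the set $\{\rho_\infty(t)=0\}$ has measure at most $4^{-p}$ for all large $p$. Hence $\rho_\infty>0$ a.e., and we can write $\lim\sqrt{\rho_p}\,u_p=\sqrt{\rho_\infty}\,u_\infty$.

The functions $\sqrt{\rho_p}$ are bounded and converge in $C([0,T];H^1)$, and $2\delta-1>1$. Therefore $\rho_p^{\delta-1/2}$ converges in $L^2(0,T;H^1)$. Also $G_p$ converges in $L^2(Q)$. We can thus pass to the limit in every term of \eqref{Gdef} and \eqref{sub}. By \eqref{gp}, the stress disappears and $E(t)+D(t)=E_*$ for all $t$.
\end{proof}

\section{Global-in-time inviscid limit}

In this section we prove the main theorems. Until Section \ref{large} we assume $\gamma\le\frac53$.

\subsection{Relaxed flows}
A \emph{relaxed flow} is a triple $(\rho,m,\Sigma)$, where $\Sigma$ may be a measure in $x$, such that
\begin{equation}\label{rel}
\rho_t+\dv m=0,\qquad m_t+\dv\Sigma=0,\qquad \Sigma\ge\F(\rho,m).
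\end{equation}
Dissipative solutions are relaxed flows with $\Sigma=\F+\mathfrak R$. So are subsolutions of viscosity $0$, with $\Sigma=\F+R$. The total energy of a relaxed flow is
\begin{equation}\label{H}
H=E+\frac12\int\tr(\Sigma-\F)=\int\Big(\frac12\tr\Sigma+c_\gamma P(\rho)\Big),\qquad c_\gamma=\frac1{\gamma-1}-\frac32 .
\end{equation}
For every $e\in\R^3$ the function $e^\top\F e$ is convex and lower semicontinuous in $(\rho,m)$. Since $\gamma\le\frac53$, we have $c_\gamma\ge0$, so $H$ has the same properties. It follows that \eqref{rel} and upper bounds on $H$ are preserved by averaging and by weak limits.

Let $V$ be a dissipative solution. Denote by $V_\ell$ the relaxed flow obtained by convolving with a non-negative mollifier $j_\ell$ in $x$ and averaging smoothly over the times in $(t,t+\ell')$. Let $h$ be the corresponding time average of $H$. Then $V_\ell$ is smooth, its derivatives are bounded in terms of $\ell,\ell'$ and $E(V(0))$, and its total energy is at most $h\le E(V(0))$. By \eqref{rel}, its density and momentum satisfy
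\begin{equation}\label{mol}
\sup_{t\ge0}\|V_\ell(t)-V(t)*j_\ell\|_{C^1}\le C_\ell\,\ell',
\end{equation}
where $C_\ell$ depends only on $\ell$ and on a bound for $E(V(0))$.

The next lemma slowly brings a relaxed flow to a constant state. After that, a small viscosity can be added at a small total cost.

\begin{lemma}\label{Lrest}
Consider a set of smooth relaxed flows with uniformly bounded derivatives and uniformly positive densities, and let $\eta,T>0$. There is $\epsilon_1>0$ such that to each flow and each $\epsilon\in[0,\epsilon_1]$ corresponds a subsolution of viscosity $\epsilon$ with the following properties. Its $(\rho,m)$ does not depend on $\epsilon$ and agrees with that of the flow on $[0,T]$. For all $t$,
\begin{equation}\label{rest}
E(t)+\frac12\int\tr R(t)\le H(t)+\eta,\qquad D(t)\le\eta ,
\end{equation}
where $H$ is the total energy of the flow. These subsolutions form a bounded family.
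\end{lemma}

\begin{proof}
Let $\chi(t)=1-\Xi(t/L)$ with $L\ge T$, so that $\chi=0$ on $[0,L]$ and $\chi=1$ on $[2L,\infty)$. Put
\begin{gather*}
(\rho_L,m^0_L,\Sigma_L)=(1-\chi)(\rho,m,\Sigma)+\chi\,(\langle\rho\rangle,\langle m\rangle,\langle\Sigma\rangle),\\
m_L=m_L^0+\dot\chi\,\nabla\Delta^{-1}(\rho-\langle\rho\rangle).
\end{gather*}
The pair $(\rho_L,m_L)$ solves the continuity equation and is constant for $t\ge2L$. By convexity $R_L=\Sigma_L-\F(\rho_L,m_L^0)\ge0$, and $E(\rho_L,m_L^0)+\frac12\int\tr R_L\le H$.

The field $F^\epsilon(\rho_L,m_L/\rho_L)+\dv R_L$ has zero mean and is uniformly $O(L^{-1}+\epsilon)$. By \eqref{pos2} we can cancel it by adding to $R_L$ a positive stress with small integrated trace. Replacing $m_L^0$ by $m_L$ changes the energy by $O(L^{-1})$, and $D\le C\epsilon L$. Choose $L$ large and then $\epsilon_1$ small.
\end{proof}

\subsection{The proof of Theorem \ref{T1}}\label{pf1}

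\textbf{Step 1:} Inviscid limits are dissipative solutions. Let $(\rho_n,u_n)$ be as in Definition \ref{dIL}. We claim that $\epsilon_n\int\rho_n^\delta\to0$ uniformly on $[0,T]$. If $\delta\le\gamma$, this follows from the energy bound. If $\delta>\gamma$, the energy bound, \eqref{BDb} and Sobolev's inequality give $\int\rho_n^{6\delta-3}\le C\epsilon_n^{-6}$. By interpolation with $\int\rho_n^\gamma\le C$,
\[
\epsilon_n\int\rho_n^\delta\le C\epsilon_n^{1-6\vartheta},\qquad \vartheta=\frac{\delta-\gamma}{6\delta-3-\gamma}<\frac16 ,
\]
which proves the claim.

The map $\SSS$ is symmetric and non-negative, so $|\SSS(G)|^2\le C\,\SSS(G):G$. By the claim, the energy inequality and the Cauchy--Schwarz inequality, the viscous stress tends to zero in $L^1((0,T)\times\Omega)$. Along a subsequence $\F(\rho_n,m_n)$ converges weakly-$*$ to some $\Sigma$. By the convexity noted after \eqref{H}, $(V,\Sigma)$ is a relaxed flow with $H\le E(V(0))$. Hence $V$ is a dissipative solution.

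\textbf{Step 2:} Approximation by subsolutions. Let $V$ be a dissipative solution and $E_0=E(V(0))$. For $n\ge2$ take $\omega=\ell=1/n$, and take $\ell'\le1/n$ so small that the right side of \eqref{mol} is at most $1/n$. Consider the smooth relaxed flow
\begin{equation}\label{mix}
(1-\omega)V_\ell+\omega\,(1,0,A\I).
\end{equation}
Its density is at least $\omega$, and its total energy is at most $(1-\omega)h+\omega A/(\gamma-1)$. For every $t\ge0$, its density and momentum converge to $V(t)$ in $L^1$ as $n\to\infty$. Set
\begin{equation}\label{Estar}
E_*=(1-\omega)E_0+\omega\Big(\frac A{\gamma-1}+1\Big).
\end{equation}
Lemma \ref{Lrest}, with $\eta=\omega/8$ and $T=n$, gives subsolutions $Z_n^\epsilon$ for $0\le\epsilon\le\epsilon_n$. Each of them is a strict family with gap $3\omega/4$.

\textbf{Step 3:} Proof of (i). Run the iteration of Section \ref{scheme} on $\{Z_n^\epsilon\}$, with no passive member, no enlargement, $T_0\ge n$ and $\sigma_0\le1/n$. Proposition \ref{Piter} gives a balanced weak solution with initial energy $E_*$, within $1/n$ of $Z_n^\epsilon$ in the distance $\dist_n$.

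The density of $Z_n^\epsilon$ does not depend on $\epsilon$. So \eqref{close} bounds $|\nabla\rho^{\delta-1/2}|_2$ on $[0,n]$ by a constant $C_n$ independent of $\epsilon$. Decrease the $\epsilon_n$ so that $\epsilon_n\downarrow0$ and $\epsilon_nC_n\le1/n$. For $\epsilon\in(\epsilon_{n+1},\epsilon_n]$ use the solution obtained from $Z_n^\epsilon$. Then \eqref{conv} holds. Since $E_*\to E_0$, the initial values converge in $\X$ by Lemma \ref{Lstrong}.

\textbf{Step 4:} Proof of (ii). Now $h$ is non-increasing, and $h(t)\to E(V(t))$ for a.e. $t$ as $n\to\infty$. Also $h(0)\to E_0$, because $V$ is weakly continuous and $E$ is weakly lower semicontinuous.

Before running the iteration, apply Lemma \ref{Ldis} to $Z_n^\epsilon$, with $\eta=\omega/8$, $T=n$ and
\[
\mathfrak d=-(1-\omega)\,\dot h\,\mathbf 1_{[0,n]} .
\]
Since $(1-\omega)h(t)+\int_0^t\mathfrak d\le(1-\omega)E_0$, the resulting subsolution is still strict. Step 3 applies to it without change. By \eqref{rest}, Lemma \ref{Ldis} and \eqref{close}, the final solution satisfies
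\[
D^\epsilon(t)-(1-\omega)\big(h(0)-h(t)\big)\to0\qquad\text{as }\epsilon\to0,
\]
for every $t$. This gives the second limit in \eqref{strong}. By the energy equality, $E^\epsilon(t)=E_*-D^\epsilon(t)\to E(V(t))$ for a.e. $t$. The first limit in \eqref{strong} now follows from \eqref{conv} and Lemma \ref{Lstrong}. \qed

\subsection{The proof of Theorem \ref{T2}}
The initial value $U_\infty$ is known only at the end of the iteration. We therefore add, at each stage, approximations of \emph{all} dissipative solutions that start near the current initial value.

\begin{lemma}\label{Ladd}
Let $\{Z\}$ be a strict family with one member, of viscosity $0$ and initial value $U$. Let $0<\omega<1$ and $T>0$. There are $\bar d,\epsilon_1>0$, $\ell\in(0,\omega]$ and a strict family $\{Z_V^\epsilon\}$ with initial value $U$, indexed by $\epsilon\in[0,\epsilon_1]$ and by the dissipative solutions $V$ with
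\[
E(V(0))\le E_*,\qquad |V(0)-U|_1\le\bar d,
\]
with the following property. The member $Z_V^\epsilon$ has viscosity $\epsilon$, its $(\rho,m)$ does not depend on $\epsilon$, and
\begin{equation}\label{add}
|(\rho,m)(t)-V(t)*j_\ell|_1\le C\omega\qquad\text{for }t\le T,
\end{equation}
where $C$ depends only on $E_*$.
\end{lemma}

\begin{proof}
Write $Z$ as a relaxed flow $(\rho,m,\Sigma)$. If $s$ is its gap, then $H\le E_*-s$. Put
\[
(\varrho,v)=\frac{1-\omega}\omega\,\big(U-V_\ell(0)\big).
\]
By \eqref{mol},
\[
\|U-V_\ell(0)\|_{C^1}\le\|U-U*j_\ell\|_{C^1}+C_\ell(\bar d+\ell').
\]
Choosing $\ell$ first and then $\bar d$ and $\ell'$, we make $(\varrho,v)$ as small as we wish in $C^1$, uniformly in $V$. We also require $C_\ell\ell'\le\omega$.

With $\phi(t)=te^{-t}$, define $\tilde Z$ by
\[
\tilde\rho=\rho+\varrho-\phi\dv v,\quad
\tilde m=m+\langle v\rangle+\dot\phi\,(v-\langle v\rangle),\quad
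\tilde\Sigma=\Sigma-\ddot\phi\,\mathcal Rv+\frac s3\I .
\]
It solves the two equations in \eqref{rel} and has initial value $U+(\varrho,v)$. If $(\varrho,v)$ is small enough, then $\tilde\rho\ge\frac12\inf\rho$, $\tilde\Sigma\ge\F(\tilde\rho,\tilde m)$, and the total energy is at most $E_*-s/4$.

The relaxed flows $(1-\omega)V_\ell+\omega\tilde Z$ all have initial value $U$ and total energy at most $E_*-\omega s/4$. Their derivatives are uniformly bounded and their densities are uniformly positive. Lemma \ref{Lrest} with $\eta=\omega s/16$ gives the required family. Estimate \eqref{add} follows from \eqref{mol}, since the energy bounds the $L^1$ norms of the densities and momenta.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{Step 1:} The starting family. Let $\bar U\in\X$. By Proposition \ref{PBFH} there is a dissipative solution with initial value $\bar U$. Fix $n$, and let $E_*$ and $Z=Z_n^0$ be as in Step 2 of Section \ref{pf1} for this solution.

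We may assume that $F^0(\rho,u)\not\equiv0$ on $(1,2)\times\Omega$. Otherwise, add to $m$ the divergence-free field $a\phi(t)\sin(2\pi x_2)(1,0,0)^\top$, where $\phi\in C_c^\infty(1,2)$ and $\phi(\frac32)=0\ne\dot\phi(\frac32)$. This makes $F^0$ nonzero at $t=\frac32$. For small $a\neq0$, \eqref{pos2} restores \eqref{sub} and leaves a positive gap.

Let $\mathcal F_0$ consist of two copies of $Z$, one passive and one active.

\textbf{Step 2:} The enlargements. At stage $q$, apply Lemma \ref{Ladd} to the current passive member, with $\omega=2^{-q-1}$ and $T=q+2$. Denote its constants by $\bar d_q,\epsilon_q,\ell_q$, and add the resulting family to $\mathcal F_q$. We may decrease $\epsilon_q$ beforehand so that $\epsilon_q\downarrow0$ and $\epsilon_qC_q\le2^{-q}$. Here $C_q$ is the bound for $|\nabla\rho^{\delta-1/2}|_2$ on $[0,q+2]$ that \eqref{close} gives for the added members; it does not depend on $\epsilon$. Choose $\sigma_q\le\bar d_q$, and choose $\sigma_0\le1/n$ small enough for Step 4 below.

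Let $U=U_\infty$. As $n\to\infty$ we have $U\to\bar U$ in $L^1$ and $E(U)=E_*\to E(\bar U)$. By Lemma \ref{Lstrong}, the set $\mathcal W$ of all data obtained in this way is dense in $\X$.

\textbf{Step 3:} Proof of (i). Let $V$ be any dissipative solution with $V(0)=U$. Then $E(V(0))=E_*$ and $|V(0)-U_q|_1\le\sigma_q\le\bar d_q$ for every $q$. So $V$ is one of the indices used at every stage.

For $\epsilon\in(\epsilon_{q+1},\epsilon_q]$, let $(\rho^\epsilon,u^\epsilon)$ be the limit of the successors of the member $Z_V^\epsilon$ added at stage $q$. By Proposition \ref{Piter} it is a balanced weak solution with initial value $U$. By \eqref{add} and \eqref{close},
\[
|(\rho^\epsilon,m^\epsilon)(t)-V(t)*j_{\ell_q}|_1\le C2^{-q}\qquad\text{for }t\le q+2 .
\]
Together with the choice of $\epsilon_q$, this proves \eqref{conv}.

\textbf{Step 4:} Proof of (ii). Convexity follows from the remarks after \eqref{H}. The active copy of $Z$ gives an energy-conserving weak solution with initial value $U$.

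The successors of the passive copy are relaxed flows with $H\le E_*$. By \eqref{st1}, their densities and momenta converge in $C([0,T];L^1)$ for every $T$. The limit $V$ is therefore a dissipative solution with initial value $U$. Its cut-offs vanish for $t\ge1$, so \eqref{st1} and \eqref{st3} show that on $[1,2]$ the functions $\sqrt\rho$ and $\sqrt\rho\,u$ of $V$ are within $\sigma_0$ of those of $Z$ in $L^2$. The densities are uniformly bounded, so the fluxes $\F$ are close in $L^1$. By Step 1, there is a test function supported in $(1,2)\times\Omega$ for which $Z$ violates the momentum equation in \eqref{EU}. If $\sigma_0$ is small, $V$ violates it too.

The final assertions follow by applying (i) to these two solutions and to their convex combinations.
\end{proof}

\subsection{The proof of Theorem \ref{T3}}\label{large}
The arguments of Sections 4 and 5 apply on $[0,T]\times\Omega$. There the condition involving $T_*$ is void, and one takes $\theta\equiv1$. Lemma \ref{Lrest} is not needed: on a bounded time interval, \eqref{pos2} turns a smooth relaxed flow with positive density directly into a subsolution of small viscosity satisfying \eqref{rest}.

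The only other use of $\gamma\le\frac53$ in Steps 2--4 of Section \ref{pf1} was the bound for the total energy of the flow \eqref{mix}. The inequality $\Sigma\ge\F$ for this flow holds for every $\gamma>1$. If $c_\gamma<0$, then \eqref{H} shows that its total energy exceeds $(1-\omega)h+\omega A/(\gamma-1)$ by
\[
|c_\gamma|\int\Big((1-\omega)\,[P(\rho)]_\ell+\omega A-P\big((1-\omega)\rho_\ell+\omega\big)\Big),
\]
where $[\,\cdot\,]_\ell$ denotes the same space-time mollification. Since $\rho\in C([0,T');L^\gamma)$, this quantity tends to zero uniformly on $[0,T]$ as $n\to\infty$. Add its supremum to $E_*$ in \eqref{Estar}. Then $E_*\to E_0$ still holds, and Steps 3 and 4 give the theorem. \qed

\appendix
\section{Useful lemmas}

The first lemma goes back to Nash; see \cite[Lemma 2.4]{DaS}.

\begin{lemma}\label{Lgeo}
For every compact set $\mathcal N$ of positive definite symmetric $3\times3$ matrices, there are finitely many $e_j\in\mathbb Z^3\setminus\{0\}$ and smooth functions $\Gamma_j$ on a neighborhood of $\mathcal N$ such that
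\[
M=\sum_j\Gamma_j(M)^2\,e_j\otimes e_j\qquad\text{for all }M\in\mathcal N .
\]
\end{lemma}

The next result is used only for the density of $\mathcal W$ in Theorem \ref{T2}.

\begin{proposition}[\cite{BFH}]\label{PBFH}
Let $1<\gamma\le\frac53$. For every $U\in\X$ there is a dissipative solution $V$ with $V(0)=U$.
\end{proposition}

The solutions of \cite{BFH} exist for every $\gamma>1$. Their momentum flux is $\F(V)+\mathfrak R_v+\mathfrak R_p\I$ with $\mathfrak R_v,\mathfrak R_p\ge0$, once the oscillation and concentration defects are added together. They satisfy
\[
E(V(t))+\frac12\tr\mathfrak R_v(\Omega)+\frac1{\gamma-1}\mathfrak R_p(\Omega)\le E(U).
\]
For $\gamma\le\frac53$ this implies Definition \ref{dEU} with $\mathfrak R=\mathfrak R_v+\mathfrak R_p\I$.

\begin{lemma}\label{Lstrong}
If $U_n,U\in\X$, $U_n\to U$ in $L^1$ and $E(U_n)\to E(U)$, then $U_n\to U$ in $\X$.
\end{lemma}

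\begin{proof}
It suffices to consider a subsequence that converges a.e. By Fatou's lemma, the kinetic and the internal energy are each lower semicontinuous along it. Their sum converges, so each of them converges. Hence $\rho_n\to\rho$ in $L^\gamma$. The functions $m_n/\sqrt{\rho_n}$ converge a.e. on $\{\rho>0\}$ to $m/\sqrt\rho$, which vanishes elsewhere, and their $L^2$ norms converge. So they converge in $L^2$.
\end{proof}

\end{document}
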